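\documentclass[11pt]{amsart}
\usepackage[top=4.2cm, bottom=4cm, left=2.4cm, right=2.4cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\sfd}{{\sf d}}
\newcommand{\X}{{\rm X}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\hBV}{\overset{\circ}{BV}}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\En}{\mathcal E}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
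\numberwithin{equation}{section}

\begin{document}

\title[Closed $BV$-extension sets and linear $W^{1,1}$-extension operators]{Closed $BV$-extension sets and\\ linear $W^{1,1}$-extension operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a complete doubling metric measure space with a weak $(1,1)$-Poincar\'e inequality every closed $BV$-extension set is a $W^{1,1}$-extension set. This answers a question of Caputo, Koivu, Lu\v{c}i\'c and Rajala. In $\R^n$ we show moreover that the extension operator can be taken linear. As a consequence, every $W^{1,1}$-extension domain in $\R^n$ admits a bounded linear extension operator. Linearity is obtained from a partition theorem for arbitrary pseudometrics on discrete cubes.
\end{abstract}

\maketitle

\section{Introduction}

At the exponent $p=1$ the Sobolev extension problem can be posed for two classes of functions, $W^{1,1}$ and $BV$. For domains the resulting notions differ. A $W^{1,1}$-extension domain is a $BV$-extension domain \cite{KMS}, while the slit disc shows that the converse fails. The gap between the two was described in \cite{GR22} for Euclidean domains and in \cite{CKR} for open subsets of metric measure spaces.

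For closed sets the problem was taken up by Caputo, Koivu, Lu\v{c}i\'c and Rajala \cite{CKLR}. They proved that a compact $BV$-extension set in $\R^2$ is a $W^{1,1}$-extension set if its complement has finitely many components \cite[Theorem 1.4]{CKLR}. They also showed that the implication can fail in a general metric measure space \cite[Example 3.7]{CKLR}. This led them to the following problem, where a PI space is a complete doubling space with a weak $(1,1)$-Poincar\'e inequality.

\begin{question}[{\cite[Question 1.3]{CKLR}}]\label{q:main}
Does the $BV$-extension property of a closed set imply its $W^{1,1}$-extension property in $\R^n$ and, more generally, in PI spaces?
\end{question}

Garc\'ia-Bravo and Rajala \cite{GR26} have since characterized the fat Sierpi\'nski carpets that are $W^{1,1}$-extension sets. They record Question \ref{q:main} as open even in the plane. We answer it in full, and then show that in $\R^n$ the extension can be made linear. Unless we say so, extension operators are not assumed to be linear.

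\subsection*{Closed extension sets in PI spaces}

Let $W^{1,1}_w$ denote the space of $BV$ functions with absolutely continuous total variation. The definitions are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:PI}
Let $(\X,\sfd,\mm)$ be a PI space and let $E\subset\X$ be closed. The following are equivalent.
\begin{enumerate}
\item $E$ is a $BV$-extension set.
\item $E$ is a $W^{1,1}$-extension set.
\item $E$ is a $W^{1,1}_w$-extension set.
\end{enumerate}
If they hold, then $W^{1,1}_w(E)=W^{1,1}(E)$ with comparable norms.
\end{theorem}

The set may be unbounded and its boundary may have positive measure. The equivalence of (2) and (3) also answers \cite[Question 3.11]{CKLR} in PI spaces. Unlike the planar argument of \cite{CKLR}, the proof does not look at the components of the complement. Near a compact set that carries the singular part of an extension, we replace the extension by a better one. The cost of gluing the two is controlled by measure density.

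\subsection*{Linear extension operators in Euclidean spaces}

Haj{\l}asz, Koskela and Tuominen \cite{HKTa} proved that for $1<p<\infty$ every $W^{1,p}$-extension domain has a bounded linear extension operator. Their method relies on the maximal function, and the case $p=1$ was left open. Linearity is delicate at this exponent: by Peetre's theorem \cite{Peetre}, the trace map from $W^{1,1}$ of a half-space onto $L^1$ of its boundary has no bounded linear right inverse. Beyond classical classes such as Lipschitz and uniform domains, linear operators have been constructed for bounded simply connected planar $W^{1,1}$-extension domains by Koskela, Rajala and Zhang \cite{KRZ}, and for fat carpets in \cite{GR26}. We need no geometric assumption. Throughout, $n\ge2$.

\begin{theorem}\label{thm:linear}
Let $E\subset\R^n$ be a closed $BV$-extension set. Then there is a bounded linear extension operator $BV(E)\to BV(\R^n)$ which maps $W^{1,1}(E)$ boundedly into $W^{1,1}(\R^n)$.
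\end{theorem}

\begin{corollary}\label{cor:domains}
For a domain $\Omega\subset\R^n$ the following are equivalent.
\begin{enumerate}
\item Every function in $W^{1,1}(\Omega)$ is the restriction of a function in $W^{1,1}(\R^n)$.
\item $\Omega$ is a $BV$-extension domain, and the restrictions of functions in $C_c^\infty(\R^n)$ are dense in $W^{1,1}(\Omega)$.
\item There is a bounded linear extension operator $W^{1,1}(\Omega)\to W^{1,1}(\R^n)$.
\end{enumerate}
\end{corollary}

The first half of the proof of Theorem \ref{thm:linear} is a statement on arbitrary sets and the homogeneous space $\hBV$. It also gives a linear operator for every $BV$-extension domain (Corollary \ref{cor:linearBV}).

\begin{theorem}\label{thm:trace}
Let $E\subset\R^n$ be measurable with positive measure. There is a linear map $P$ from $\{v|_E: v\in\hBV(\R^n)\}$ to $\hBV(\R^n)$ such that, for every $v\in\hBV(\R^n)$ and $u=v|_E$,
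\[
Pu=u\ \text{ on }E\qquad\text{and}\qquad |D(Pu)|(\R^n)\le C(n)\,|Dv|(\R^n).
\]
\end{theorem}

We prove Theorem \ref{thm:trace} in Section \ref{sec:BV} by discretization, using two ideas from the theory of graph algorithms. Partitions into sets of small diameter give retractions onto a prescribed set of vertices, as in \cite{CKRab,LN}. The minimax theorem then gives one random retraction that works for all metrics, as in \cite{Moitra,EGKRTT}. Suitable partitions are known for planar graphs \cite{KPR}, but in general graphs they lose a logarithm \cite{GVY}. The new ingredient is Theorem \ref{thm:partition}: there is no such loss in cubes of $\Z^n$, provided that all edges are counted with equal weight. One step of its proof is inspired by Young's decomposition of cycles into quasiminimizers \cite{Young}.

The resulting extension may jump on $\partial E$. Peetre's theorem warns that jumps cannot always be removed linearly. In Section \ref{sec:W11} we use the extension property of $E$ to factor the jump through $\ell^1$, after which it can be removed. This part is Euclidean, and we do not prove linearity in general PI spaces; see Question \ref{q:open}.

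\section{Preliminaries}\label{sec:prelim}

\paragraph{\bf General notation}
The metric space $(\X,\sfd)$ is complete and separable, and the Borel measure $\mm$ is finite on bounded sets. We write $B(F,r)$ for the open $r$-neighborhood of a set $F$, $u_A$ for the mean of $u$ on $A$, and $\lip f(x)=\limsup_{y\to x}|f(y)-f(x)|/\sfd(x,y)$. For a Borel set $E$, the support of $\mm|_E$ is denoted by $E_0$. Equalities between functions hold almost everywhere. In $\R^n$ the measure is the Lebesgue measure $|\cdot|$.

\smallskip
\paragraph{\bf Function spaces}
We use the spaces of \cite{CKLR}. For a Borel set $E$, a function $u\in L^1_\loc(\mm|_E)$ and an open set $A\subset\X$, let
\[
|Du|_E(A)=\inf\Big\{\liminf_{k\to\infty}\int_{A\cap E}\lip f_k\,\d\mm:\ f_k\in\Lip_\loc(A),\ f_k\to u\text{ in }L^1_\loc(A,\mm|_E)\Big\}.
\]
This extends to a Borel measure \cite{Mir}. We write $|Du|$ when $E=\X$, and $|Du|^s$ for its singular part with respect to $\mm$. The space $\hBV(E)$ is defined by $|Du|_E(E)<\infty$, and $BV(E)=\hBV(E)\cap L^1(E)$ has the norm $\|u\|_{L^1(E)}+|Du|_E(E)$. For open subsets of $\R^n$ these are the classical spaces.

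Let $E$ be closed. Then $|Du|_E$ is concentrated on $E_0$, so $BV(E)=BV(E_0)$. We set
\[
W^{1,1}_w(E)=\{u\in BV(E):|Du|_E\ll\mm\},
\]
with the $BV$ norm. By $W^{1,1}(E)$ we mean the Newtonian space of $(E,\sfd,\mm|_E)$, which agrees with the space defined by test plans \cite{AILP}. By \cite[Section 8]{AD},
\begin{equation}\label{eq:inclusion}
W^{1,1}(E)\subset W^{1,1}_w(E)\qquad\text{and}\qquad\|u\|_{BV(E)}\le\|u\|_{W^{1,1}(E)}.
\end{equation}
Restriction from $\X$ to $E$ does not increase the $W^{1,1}$ norm, and $|Dv|_E\le|Dv|$ for $v\in BV(\X)$. For $u,v\in\hBV(E)$ and a Lipschitz function $\eta\colon\X\to[0,1]$ we have the Leibniz rule
\begin{equation}\label{eq:Leibniz}
|D(\eta u+(1-\eta)v)|_E\le\eta|Du|_E+(1-\eta)|Dv|_E+|u-v|\,(\lip\eta)\,\mm|_E .
\end{equation}
It follows from the pointwise rule for optimal approximating sequences, whose energy densities converge weakly to the total variation measures.

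\begin{definition}
Let $\mathcal A$ be one of $BV$, $W^{1,1}$, $W^{1,1}_w$. We call $E$ an \emph{$\mathcal A$-extension set} if there are a constant $C$ and a map $T\colon\mathcal A(E)\to\mathcal A(\X)$ with $Tu=u$ on $E$ and $\|Tu\|_{\mathcal A(\X)}\le C\|u\|_{\mathcal A(E)}$ for all $u$. The least such $C$ is denoted by $\|T\|$.
\end{definition}

\subsection{PI spaces}
A \emph{PI space} is a space in which $\mm$ is doubling and, for some $C,\lambda\ge1$,
\begin{equation}\label{eq:Poincare}
\int_B|v-v_B|\,\d\mm\le Cr\,|Dv|(\lambda B)
\end{equation}
for all balls $B=B(x,r)$ and all $v\in\hBV(\X)$. Such a space is proper. We use two known facts about PI spaces. First, there is $q>1$ such that
\begin{equation}\label{eq:Sobolev}
\frac{\mm(B\cap\{|v-v_B|\ge1/2\})}{\mm(B)}\le C\Big(\frac{r\,|Dv|(\X)}{\mm(B)}\Big)^q
\end{equation}
for all $B=B(x,r)$ and $v\in BV(\X)$; see \cite[Theorem 5.1]{HK} and \cite[Proposition 2.11]{CKLR}. Second, by \cite[Theorem 4.6 and Remark 4.7]{HKLL},
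\begin{equation}\label{eq:HKLL}
W^{1,1}_w(\X)=W^{1,1}(\X)\quad\text{with comparable norms.}
\end{equation}

We also need the Whitney smoothing of \cite{GR22,CKR}, in the following linear form.

\begin{lemma}\label{lem:smoothing}
Let $F$ be a nonempty closed subset of a PI space. There is a bounded linear map $\mathcal S\colon BV(\X)\to BV(\X)$ such that $\mathcal Sv=v$ on $F$, the function $\mathcal Sv$ is locally Lipschitz in $\X\setminus F$, and $|D(\mathcal Sv-v)|(F)=0$.
\end{lemma}

\begin{proof}
Take a Whitney cover of $\X\setminus F$ by balls $B_i$ of radii $r_i\le1$, such that the balls $\lambda B_i\subset\X\setminus F$ have bounded overlap. Take a locally finite partition of unity by $C/r_i$-Lipschitz functions $\varphi_i$ with $\spt\varphi_i\subset B_i$. Set $\mathcal Sv=v+\sum_i\varphi_i(v_{B_i}-v)$. By \eqref{eq:Leibniz} and \eqref{eq:Poincare}, the $i$-th term has $BV$ norm at most $C|Dv|(\lambda B_i)$, and its variation does not charge $F$. So the series converges absolutely in $BV(\X)$, and the claims follow.
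\end{proof}

\section{Extension sets in PI spaces}\label{sec:PI}

In this section $\X$ is a PI space and $E$ is a Borel $BV$-extension set with $\mm(E)>0$ and extension operator $T$. Constants depend only on $\|T\|$ and on the doubling and Poincar\'e constants.

\subsection{Measure density}
The next lemma goes back to \cite{HKTa,HKTb}; for bounded sets see \cite[Proposition 4.2]{CKLR}. We include a proof because we allow unbounded sets.

\begin{lemma}\label{lem:density}
There is $c>0$ such that $\mm(E\cap B(x,r))\ge c\,\mm(B(x,r))$ for all $x\in E_0$ and $0<r\le1$.
\end{lemma}

\begin{proof}
Suppose first that no $y\in E_0$ satisfies $r/4\le\sfd(x,y)\le r/2$, and put $A=E\cap B(x,r/4)$. Then $\|\chi_A\|_{BV(E)}=\mm(A)>0$. Let $v=T\chi_A$ and $a=\mm(A)/\mm(B(x,1))$. If $v_{B(x,1)}\ge1/2$, then $a\ge1/(2\|T\|)$. Otherwise \eqref{eq:Sobolev} on $B(x,1)$ gives $a\le Ca^q$. In both cases $a\ge c$, which suffices.

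Now suppose that such a point $y$ exists. The balls $B(x,r/8)$ and $B(y,r/8)$ are disjoint and lie in $B=B(x,r)$. Let $z$ be the center of the one in which $E$ has smaller measure. For $k\ge0$ put
\[
r_k=(1+2^{-k})r/16,\qquad a_k=\mm(E\cap B(z,r_k))/\mm(B).
\]
Take a $C2^k/r$-Lipschitz function $0\le u_k\le1$, supported in $B(z,r_k)$ and equal to $1$ on $B(z,r_{k+1})$. Then $\|u_k\|_{BV(E)}\le C2^kr^{-1}a_k\mm(B)$. The function $Tu_k$ takes each of the values $0$ and $1$ on a subset of $B$ of measure at least $a_{k+1}\mm(B)$. So \eqref{eq:Sobolev} gives $a_{k+1}\le C(2^ka_k)^q$. As $q>1$, this forces $a_k\to0$ if $a_0$ is below a threshold depending only on $C$ and $q$. Since $z\in E_0$, we have $\inf_ka_k>0$. Hence $a_0\ge c$.
\end{proof}

It follows that a function vanishing on $E$ can be cut off at a cost that does not depend on the scale.

\begin{lemma}\label{lem:cutoff}
Let $\emptyset\ne F\subset E_0$, $0<r\le1$ and $\zeta=\max\{1-2\dist(\cdot,F)/r,0\}$. If $w\in\hBV(\X)$ vanishes on $E\cap B(F,r)$, then
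\[
\|\zeta w\|_{BV(\X)}\le C|Dw|(B(F,2\lambda r)).
\]
\end{lemma}

\begin{proof}
Let $\{x_i\}$ be a maximal $r$-separated subset of $F$ and let $B_i=B(x_i,2r)$. By Lemma \ref{lem:density}, $w$ vanishes on a subset of $B_i$ of measure at least $c\,\mm(B_i)$. Hence \eqref{eq:Poincare} gives $\int_{B_i}|w|\,\d\mm\le Cr|Dw|(\lambda B_i)$. The balls $B_i$ cover $B(F,r)$ and the balls $\lambda B_i$ have bounded overlap. Therefore $\int_{B(F,r)}|w|\,\d\mm\le Cr|Dw|(B(F,2\lambda r))$, and \eqref{eq:Leibniz} concludes the proof.
\end{proof}

\subsection{From $BV$-extension to $W^{1,1}$-extension}

\begin{proposition}\label{prop:ac}
If $E$ is closed, then every $u\in W^{1,1}_w(E)$ has an extension $U\in W^{1,1}_w(\X)$ with $\|U\|_{BV(\X)}\le C\|u\|_{BV(E)}$.
\end{proposition}

\begin{proof}
We may assume that $E=E_0$ and $u\neq0$. For $v\in BV(\X)$ put $s(v)=|Dv|^s(E)$. This is a seminorm bounded by the $BV$ norm.

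\smallskip
{\sc Step 1.} We show that for every extension $v\in BV(\X)$ of $u$ and every $\varepsilon>0$ there is an extension $v'$ of $u$ with
\begin{equation}\label{eq:improve}
s(v')\le C\varepsilon\qquad\text{and}\qquad\|v'-v\|_{BV(\X)}\le C(s(v)+\varepsilon).
\end{equation}
We may assume $s(v)>0$. Choose a nonempty compact set $K\subset E$ with $\mm(K)=0$ and $|Dv|^s(E\setminus K)<\varepsilon$. Since $|Du|_E\ll\mm$, there is an open set $N\supset K$ with $|Du|_E(N)<\varepsilon$. Fix a Lipschitz function $0\le\eta\le1$ with compact support in $N$ and equal to $1$ near $K$. The definition of $|Du|_E(N)$ gives $f\in\Lip_\loc(N)$ with
\[
\int_{E\cap\spt\eta}\lip f\,\d\mm<\varepsilon,\qquad(1+\Lip(\eta))\int_{E\cap\spt\eta}|u-f|\,\d\mm<\varepsilon.
\]
After cutting $f$ off away from $\spt\eta$, we may assume that it is Lipschitz on $\X$ with compact support. By \eqref{eq:Leibniz}, the function $g=\eta(u-f)$ satisfies $\|g\|_{BV(E)}\le3\varepsilon$. Thus $\bar v=f+Tg$ equals $u$ on $E\cap\{\eta=1\}$, and $|D\bar v|^s(\X)\le3\|T\|\varepsilon$.

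The function $w=\bar v-v$ vanishes on $E$ near $K$, and $|Dw|(K)\le s(v)+3\|T\|\varepsilon$ because $\mm(K)=0$. Take $r\le1$ so small that $\eta=1$ on $B(K,r)$ and $|Dw|(B(K,2\lambda r)\setminus K)<\varepsilon$. Let $\zeta$ be as in Lemma \ref{lem:cutoff} with $F=K$, and set
\[
v'=v+\zeta w=\zeta\bar v+(1-\zeta)v.
\]
Then $v'$ extends $u$, and Lemma \ref{lem:cutoff} gives the second estimate in \eqref{eq:improve}. Since $\zeta=1$ on $K$, the rule \eqref{eq:Leibniz} gives $s(v')\le|D\bar v|^s(\X)+|Dv|^s(E\setminus K)\le C\varepsilon$.

\smallskip
{\sc Step 2.} Start from $v_0=Tu$, and obtain $v_k$ from $v_{k-1}$ by Step 1 with $\varepsilon=2^{-k}\|u\|_{BV(E)}$. Then $\sum_k\|v_k-v_{k-1}\|_{BV(\X)}\le C\|u\|_{BV(E)}$. So $v_k$ converges in $BV(\X)$ to an extension $v$ of $u$ with $s(v)=0$ and $\|v\|_{BV(\X)}\le C\|u\|_{BV(E)}$. Take $U=\mathcal Sv$, with $\mathcal S$ given by Lemma \ref{lem:smoothing} for $F=E$.
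\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PI}]
The case $\mm(E)=0$ is trivial. Each of (2) and (3) implies (1) in any metric measure space, by \cite[Proposition 3.4]{CKLR}. Assume (1). Proposition \ref{prop:ac} is precisely (3). By \eqref{eq:HKLL} its extension $U$ satisfies
\[
\|u\|_{W^{1,1}(E)}\le\|U\|_{W^{1,1}(\X)}\le C\|u\|_{BV(E)}.
\]
Together with \eqref{eq:inclusion}, this gives (2) and the last claim.
\end{proof}

\section{Linear $BV$-extension operators in Euclidean spaces}\label{sec:BV}

In the first two subsections a \emph{cube} is a discrete dyadic cube $S=2^ka+\{0,\dots,2^k-1\}^n$, where $k\ge0$ and $a\in\Z^n$. Its side is $\ell(S)=2^k$, and we put $\sigma(S)=\ell(S)^{n-1}$. We fix a cube $Q_0$ and consider only its subcubes. An \emph{edge} $xy$ is an unordered pair of points of $Q_0$ at Euclidean distance $1$. At most $2n\sigma(S)$ edges have exactly one endpoint in $S$. A partition \emph{cuts} an edge if the endpoints lie in different parts. For a pseudometric $\rho$ on $Q_0$ we set
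\[
\En(\rho;S)=\sum_{xy\subset S}\rho(x,y),\qquad\En(\rho)=\En(\rho;Q_0),
\]
where the sum runs over edges.

\subsection{Partitions of discrete cubes}

\begin{theorem}\label{thm:partition}
For every pseudometric $\rho$ on $Q_0$ and every $\Delta>0$ there is a partition of $Q_0$ into sets of $\rho$-diameter at most $\Delta$ which cuts at most $C(n)\En(\rho)/\Delta$ edges.
\end{theorem}

We introduce some notation for the proof. Let
\[
B_\rho(z,t)=\{x\in Q_0:\rho(x,z)\le t\},\qquad\mu(A)=\sum_{x\in A}\ \sum_{y:\,xy\text{ is an edge}}\rho(x,y).
\]
Thus $\mu$ is a measure with $\mu(Q_0)=2\En(\rho)$. Let $\partial(A;S)$ be the number of edges in $S$ with exactly one endpoint in $A$. An edge $xy$ is counted in $\partial(B_\rho(z,\tau);S)$ only for $\tau$ in an interval of length at most $\rho(x,y)$. Averaging over $\tau$, we see that for each $t\ge0$ there is $\tau\in[t,t+1]$ with
\begin{equation}\label{eq:coarea}
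\partial(B_\rho(z,\tau);S)\le\mu(S\cap B_\rho(z,t+1)).
\end{equation}
We say that $S$ is \emph{centered at} $z$ if $B_\rho(z,1)$ contains more than half of $S$. Two centers of the same cube are at $\rho$-distance at most $2$.

The second part of the next lemma is a form of the classical boxing inequality. Put $C_1=2^{n+2}$.

\begin{lemma}\label{lem:boxing}
Let $S$ be a cube, $z\in Q_0$ and $t\ge0$, and write $m=\mu(S\cap B_\rho(z,t+1))$.
\begin{enumerate}
\item If $\#(S\cap B_\rho(z,t))\ge2^{-n-1}\#S$ and $m\le2^{-n-3}\sigma(S)$, then $S$ is centered at a point of $B_\rho(z,t)$.
\item If $\#(S\cap B_\rho(z,t))\ge\frac12\#S$, then $S\setminus B_\rho(z,t+1)$ is covered by disjoint cubes $S'\subset S$ such that $\#(S'\cap B_\rho(z,t+1))\ge\frac12\#S'$ and $\sum\sigma(S')\le C_1m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Join each ordered pair $y,y'\in S$ by the lattice path that adjusts the coordinates one at a time, in their natural order. Every edge lies on at most $\ell(S)^{n+1}$ of these paths.

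(1) Let $y\in S\cap B_\rho(z,t)$ and $\rho(y,y')>1$. Follow the path from $y$ to $y'$ until it first leaves $B_\rho(y,1)$. This part has $\rho$-length greater than $1$, and each of its edges has an endpoint in $S\cap B_\rho(z,t+1)$. Hence
\[
\sum_{y\in S\cap B_\rho(z,t)}\#(S\setminus B_\rho(y,1))\le\ell(S)^{n+1}m\le2^{-n-3}(\#S)^2,
\]
and some term of the sum is at most $\#S/4$.

(2) The same paths show that, for every cube $S'$ and every set $A$,
\begin{equation}\label{eq:isoperimetric}
\#(S'\cap A)\,\#(S'\setminus A)\le\ell(S')^{n+1}\partial(A;S').
\end{equation}
Take $\tau$ as in \eqref{eq:coarea} and let $A=S\setminus B_\rho(z,\tau)$. Consider the maximal subcubes of $S$ in which $A$ has density greater than $1/2$. They cover $A$ and are different from $S$. Let the cubes $S'$ be the maximal ones among their dyadic parents. In each $S'$ the density of $A$ lies in $(2^{-n-1},1/2]$, so \eqref{eq:isoperimetric} gives $\sigma(S')\le C_1\partial(A;S')$. Now sum and use \eqref{eq:coarea}.
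\end{proof}

We shall use the following Vitali selection. Given $t>0$ and finitely many pairs $(S,z)$, go through them in order of nonincreasing side. Keep a pair if $S\cap B_\rho(z,t)$ is disjoint from the corresponding sets of the pairs already kept. Then for every pair $(S,z)$ there is a kept pair $(S^*,z^*)$ with $S\subset S^*$ and $\rho(z,z^*)\le2t$.

\begin{lemma}\label{lem:Frostman}
Let $L\ge1$, and let $Q$ be a cube with $\mu(S)\le L\sigma(S)$ for all cubes $S\subset Q$. Then $Q$ has a partition into sets of $\rho$-diameter at most $62$ such that at most $C(n,L)\sigma(Q)$ edges of $Q_0$ are cut by it or have exactly one endpoint in $Q$.
\end{lemma}

\begin{proof}
Put $\eta=(2C_1^2L)^{-1}\le2^{-n-3}$ and $C_2=2(1+L/\eta)$. We prove by induction on $\ell(Q)$ that $Q$ has a cover
\begin{equation}\label{eq:cover}
Q=\bigcup_iS_i\cap B_\rho(z_i,30),\qquad S_i\subset Q\text{ cubes},\qquad\sum_i\sigma(S_i)\le C_2\sigma(Q).
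\end{equation}
This is trivial if $Q$ is a point. Call $x\in Q$ \emph{light} if
\[
\mu(S\cap B_\rho(x,15))\le\eta\,\sigma(S)\quad\text{for all cubes $S$ with }x\in S\subset Q,
\]
and \emph{heavy} otherwise.

\smallskip
{\sc Step 1: heavy points.} Apply the Vitali selection with $t=15$ to the pairs $(S,x)$, $x\in S\subset Q$, that violate this inequality. For the kept pairs $(S_i,x_i)$, the sets $S_i\cap B_\rho(x_i,30)$ cover the heavy points, and $\sum_i\sigma(S_i)\le\mu(Q)/\eta\le(L/\eta)\sigma(Q)$.

\smallskip
{\sc Step 2: centers for light points.} Let $x$ be light. The cube $\{x\}$ is centered at $x$. Suppose that $x\in S\subsetneq Q$ and that $S$ is centered at a point $z$ with $\rho(x,z)\le7$. Then Lemma \ref{lem:boxing}(1) applies to the parent of $S$ with $t=1$, and shows that the parent is centered at a point $z'$ with $\rho(z,z')\le1$. We continue upwards until the cube is $Q$ or the center is at distance more than $7$ from $x$. This gives a cube $R_x\ni x$ centered at a point $y_x$ with $\rho(x,y_x)\le8$.

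The light points with $R_x=Q$ lie in a single set $Q\cap B_\rho(z,10)$, where $z$ is any center of $Q$. The remaining light points satisfy $7<\rho(x,y_x)\le8$.

\smallskip
{\sc Step 3: the remaining light points.} Apply the Vitali selection with $t=2$ to their pairs $(R_x,y_x)$, and denote the kept pairs by $(R_j,y_j)$. Each remaining point $x$ can be assigned to an index $j$ with
\[
x\in R_j\qquad\text{and}\qquad3<\rho(x,y_j)\le12.
\]
By Lemma \ref{lem:boxing}(2) with $t=1$, the set $R_j\setminus B_\rho(y_j,2)$ is covered by cubes $S'$ with $\sum\sigma(S')\le C_1\mu(R_j\cap B_\rho(y_j,2))$, each having at least half of its points in $B_\rho(y_j,2)$. Discard the cubes that contain no point assigned to $j$. If $S'$ contains such a point $x$, then $B_\rho(y_j,3)\subset B_\rho(x,15)$, and so $\mu(S'\cap B_\rho(y_j,3))\le\eta\sigma(S')$. By Lemma \ref{lem:boxing}(2) with $t=2$, the set $S'\setminus B_\rho(y_j,3)$ is covered by cubes $S''$ with $\sum\sigma(S'')\le C_1\eta\sigma(S')$.

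Taken over all $j$ and $S'$, the cubes $S''$ cover the remaining light points. As the sets $R_j\cap B_\rho(y_j,2)$ are disjoint,
\[
\sum\sigma(S'')\le C_1^2\eta\,\mu(Q)\le\tfrac12\sigma(Q).
\]
In particular the cubes $S''$ are proper subcubes of $Q$, and the induction hypothesis applies to them. Adding the sets from Steps 1 and 2, we get a cover with total $(L/\eta+1+C_2/2)\sigma(Q)=C_2\sigma(Q)$. This proves \eqref{eq:cover}.

\smallskip
{\sc Step 4: the partition.} By \eqref{eq:coarea} we can choose $\tau_i\in[30,31]$ so that at most $(L+2n)\sigma(S_i)$ edges have exactly one endpoint in $A_i=S_i\cap B_\rho(z_i,\tau_i)$. The sets $A_i\setminus\bigcup_{j<i}A_j$ form the required partition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partition}]
By scaling we may take $\Delta=62$. Replacing $\rho$ by $\min\{\rho,63\}$, we may assume that $\rho\le63$. The edges with exactly one endpoint in a cube $S$ then have total $\rho$-length at most $b\,\sigma(S)$, where $b=126n$.

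Call $S$ \emph{dense} if $\En(\rho;S)>2b\,\sigma(S)$. A cube that is not dense satisfies $\mu(S)\le5b\,\sigma(S)$. Summing over the children, a minimal dense cube satisfies $\mu(S)\le10b\,\sigma(S)$. Let $C_3$ be the constant of Lemma \ref{lem:Frostman} for $L=10b$.

Suppose first that there are no dense cubes. If $\mu(Q_0)>2^{-n-3}\sigma(Q_0)$, apply Lemma \ref{lem:Frostman} to $Q_0$. Otherwise Lemma \ref{lem:boxing}(1), with $t=63$, shows that $Q_0$ is centered at some $z$. By Lemma \ref{lem:boxing}(2), the complement of $B_\rho(z,2)$ is covered by disjoint cubes $S'$ with $\sum\sigma(S')\le C_1\mu(Q_0)$. Partition each $S'$ by Lemma \ref{lem:Frostman}, and let the rest of $Q_0$ be one part. In both cases at most $C_4\En(\rho)$ edges are cut, where $C_4=2^{n+4}C_3$.

We prove the same bound in general by induction on the integer part of $\En(\rho)$. If $\En(\rho)<1$, there are no dense cubes. Suppose that there is a dense cube, and let $S$ be a minimal one. Let $\pi\colon Q_0\to Q_0$ collapse $S$ to one of its points and fix all points outside $S$. The pseudometric $\rho'(x,y)=\rho(\pi(x),\pi(y))$ satisfies $\rho'\le63$ and
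\[
\En(\rho')\le\En(\rho)-\En(\rho;S)+b\,\sigma(S)\le\En(\rho)-b\,\sigma(S).
\]
Take the partition for $\rho'$ given by the induction hypothesis, and restrict it to $Q_0\setminus S$, where $\rho'=\rho$. On $S$ use Lemma \ref{lem:Frostman} for $\rho$. The number of cut edges is at most $C_4\En(\rho')+C_3\sigma(S)\le C_4\En(\rho)$.
\end{proof}

\subsection{Retractions}
A \emph{retraction} onto $A\subset Q_0$ is a map $\phi\colon Q_0\to A$ that fixes the points of $A$. We write $\phi^*\rho(x,y)=\rho(\phi(x),\phi(y))$. The proof of the next proposition adapts the arguments of \cite{CKRab,LN,Moitra}.

\begin{proposition}\label{prop:retraction}
For every nonempty $A\subset Q_0$ there is a random retraction $\phi$ onto $A$ such that
\[
\mathbb E\,\En(\phi^*\rho)\le C(n)\En(\rho)\qquad\text{for every pseudometric $\rho$ on $Q_0$.}
\]
\end{proposition}

\begin{proof}
There are finitely many retractions, the pseudometrics with $\En(\rho)\le1$ form a compact convex set, and $\En(\phi^*\rho)$ is linear in $\rho$. By the minimax theorem it suffices to find, for each fixed $\rho$, one retraction with $\En(\phi^*\rho)\le C(n)\En(\rho)$.

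Let $h(x)=\min_{a\in A}\rho(x,a)$. For $k\in\Z$ put $V_k=\{2^k\le h<2^{k+1}\}$ and
\[
h_k(x)=\dist\big(h(x),\R\setminus(2^{k-1},2^{k+2})\big),\qquad\rho_k(x,y)=\min\{\rho(x,y),h_k(x)+h_k(y)\}.
\]
Since $h_k$ is $1$-Lipschitz for $\rho$, the function $\rho_k$ is a pseudometric. For each $x$ at most three of the numbers $h_k(x)$ are nonzero, so $\sum_k\rho_k\le6\rho$.

For each of the finitely many $k$ with $V_k\neq\emptyset$, apply Theorem \ref{thm:partition} to $\rho_k$ with $\Delta=2^{k-2}$. Call the parts that meet $V_k$ the \emph{$k$-clusters}. In each $k$-cluster $U$ fix a point $x_U\in V_k$ and a point $a_U\in A$ nearest to $x_U$. Since $h_k(x_U)\ge2^{k-1}$, every $y\in U$ satisfies $\rho(x_U,y)\le2^{k-2}$. Hence $h(y)>0$ and $\rho(y,a_U)\le2^{k+2}$.

If $h(x)>0$, let $k(x)$ be the largest $k$ for which $x$ lies in a $k$-cluster $U$, and set $\phi(x)=a_U$. If $h(x)=0$, put $k(x)=-\infty$ and let $\phi(x)$ be a point of $A$ at distance zero from $x$, with $\phi(x)=x$ on $A$.

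Consider an edge $xy$ with $k=k(x)\ge k(y)$. If $k=-\infty$, then $\phi^*\rho(x,y)=\rho(x,y)$. If $k$ is finite and the $k$-th partition does not cut $xy$, then $\phi(x)=\phi(y)$. Otherwise $\phi^*\rho(x,y)\le\rho(x,y)+2^{k+3}$. Therefore
\[
\En(\phi^*\rho)\le\En(\rho)+\sum_k2^{k+3}\,\frac{C(n)\En(\rho_k)}{2^{k-2}}\le C(n)\En(\rho).\qedhere
\]
\end{proof}

\subsection{From discrete cubes to $\R^n$}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Divide $[-2^j,2^j)^n$ into half-open dyadic cells $q$ of side $2^{-j}$, and identify the set of cells with a discrete cube. Let $A_j$ be the set of cells with $|q\cap E|\ge|q|/2$. It is nonempty for large $j$. Let $\phi_j$ be the random retraction onto $A_j$ given by Proposition \ref{prop:retraction}. For $u=v|_E$ define
\[
P_ju=\mathbb E\,u_{E\cap\phi_j(q)}\quad\text{on the cell }q,
\]
and $P_ju=0$ outside the cells. This depends only on $u$, and linearly.

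Put $f(q)=v_{q\cap E}$ for $q\in A_j$ and $f(q)=v_q$ for the other cells, and let $\rho(q,q')=|f(q)-f(q')|$. If $q$ and $q'$ are adjacent and $R$ is the interior of their union, the Poincar\'e inequality gives $2^{-j(n-1)}\rho(q,q')\le C(n)|Dv|(R)$. Hence
\[
|D(P_ju)|\big((-2^j,2^j)^n\big)\le2^{-j(n-1)}\,\mathbb E\,\En(\phi_j^*\rho)\le C(n)2^{-j(n-1)}\En(\rho)\le C(n)|Dv|(\R^n).
\]

By the Lebesgue differentiation theorem, $P_ju\to u$ almost everywhere on $E$. On a ball that meets $E$ in positive measure, the functions $P_ju$ minus their means are bounded in $L^1$ by the Poincar\'e inequality. Fatou's lemma on $E$ then shows that the means are bounded too. Thus $(P_ju)_j$ is bounded in $BV_\loc(\R^n)$, and so relatively compact in $L^1_\loc(\R^n)$.

Fix a free ultrafilter on $\mathbb N$, and let $Pu$ be the limit of $P_ju$ in $L^1_\loc(\R^n)$ along it. Then $P$ is linear and $Pu=u$ on $E$. The estimate follows from the lower semicontinuity of the total variation.
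\end{proof}

\begin{corollary}\label{cor:linearBV}
Every Borel $BV$-extension set $E\subset\R^n$ admits a bounded linear extension operator $BV(E)\to BV(\R^n)$.
\end{corollary}

\begin{proof}
We may assume $|E|>0$. Let $\zeta$ be as in Lemma \ref{lem:cutoff} with $F=E_0$ and $r=1$. The map $u\mapsto\zeta Pu$ is a linear extension operator. If $v$ is an extension of $u$ with $\|v\|_{BV(\R^n)}\le C\|u\|_{BV(E)}$, then $\zeta Pu=\zeta v+\zeta(Pu-v)$, and $Pu-v$ vanishes on $E$. The norm bound follows from Lemma \ref{lem:cutoff} and Theorem \ref{thm:trace}.
\end{proof}

\section{Linear $W^{1,1}$-extension operators in Euclidean spaces}\label{sec:W11}

In this section $E\subset\R^n$ is a closed $BV$-extension set. As before, we may assume that $E=E_0\ne\emptyset$. We let $T$ be the linear operator of Corollary \ref{cor:linearBV} and write $\|u\|=\|u\|_{BV(E)}$. Constants depend only on $n$ and $\|T\|$. For the fine properties of $BV$ functions we refer to \cite[Chapter 3]{AFP}.

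\subsection{One-sided points}
For a unit vector $e$, let $\mathcal C(e)$ be the open cone of nonzero vectors making an angle less than $\pi/4$ with $e$. The sets
\[
\Sigma(e,\delta)=\{x\in E: E\cap B(x,\delta)\cap(x+\mathcal C(e))=\emptyset\}
\]
are closed. Let $\Sigma$ be their union over $e$ in a countable dense set of directions and over $\delta\in\{1,\frac12,\frac13,\dots\}$.

\begin{lemma}\label{lem:onesided}
If $w\in BV(\R^n)$ vanishes on $E$, then $|Dw|(E\setminus\Sigma)=0$.
\end{lemma}

\begin{proof}
Up to an $\HH$-null set, which $|Dw|$ does not charge, each point is either a point where $w$ has an approximate limit or a jump point of $w$. At points of $E$ of the first kind the limit is $0$, by Lemma \ref{lem:density}. The measure $|Dw|$ does not charge the set where the approximate limit is $0$ \cite[Proposition 3.92]{AFP}.

It remains to show that every jump point $x\in E$ lies in $\Sigma$. One of the two one-sided limits at $x$ is nonzero, say on the half-space $H=\{y:(y-x)\cdot\nu>0\}$. Then $E\cap H$ has density zero at $x$. Choose one of our directions $e$ at an angle less than $\pi/8$ from $\nu$. For $y\in x+\mathcal C(e)$ the ball $B(y,|y-x|/3)$ lies in $H$. By Lemma \ref{lem:density}, no such $y$ close to $x$ can belong to $E$. Thus $x\in\Sigma$.
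\end{proof}

A \emph{patch} is a nonempty compact subset $K$ of some $\Sigma(e,\delta)$ with diameter less than $\delta/2$. Given a patch, choose coordinates $y=(y',y_n)$ in which $e$ is the last basis vector, and put
\[
\gamma(y')=\min_{x\in K}(x_n+|y'-x'|),\qquad H^\pm=\{y:\pm(y_n-\gamma(y'))>0\}.
\]
The function $\gamma$ is $1$-Lipschitz and $H^+=\bigcup_{x\in K}(x+\mathcal C(e))$. Hence
\begin{equation}\label{eq:empty}
E\cap H^+\cap B(K,\delta/2)=\emptyset,
\end{equation}
and $K$ lies on the graph $\Gamma$ of $\gamma$. In particular $\Sigma$ has $\sigma$-finite $\HH$ measure, and $|\Sigma|=0$.

A function $v\in BV(\R^n)$ has traces $v^\pm$ on $\Gamma$ from $H^\pm$. They satisfy
\begin{equation}\label{eq:traces}
\lim_{r\to0}r^{-n}\int_{B(x,r)\cap H^\pm}|v-v^\pm(x)|\,\d y=0\qquad\text{for $\HH$-a.e. }x\in\Gamma.
\end{equation}
Define $J_Kv=(v^+-v^-)|_K\in L^1(K)$, where $L^1(K)$ is taken with respect to $\HH$. Then $J_K$ is linear and $\|J_Kv\|_{L^1(K)}=|Dv|(K)$.

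\begin{lemma}\label{lem:lifting}
Let $K$ be a patch.
\begin{enumerate}
\item For every $f\in L^1(K)$ there is $w\in BV(\R^n)$ vanishing on $E$, with $J_Kw=f$, $|Dw|^s(\R^n\setminus K)=0$ and $\|w\|_{BV(\R^n)}\le C\|f\|_{L^1(K)}$.
\item $|Du|_E(K)=0$ for every $u\in BV(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $f$ by zero to $\Gamma$. By Gagliardo's theorem, in the form of \cite[Proposition 2.15]{Giusti} and after flattening $\Gamma$, for every $\varepsilon>0$ there is $w_0\in W^{1,1}(H^+)$ with trace $f$ and
\[
\|\nabla w_0\|_{L^1(H^+)}\le C\|f\|_{L^1(K)},\qquad\|w_0\|_{L^1(H^+)}\le\varepsilon\|f\|_{L^1(K)}.
\]
Multiply $w_0$ by a Lipschitz cutoff equal to $1$ on $K$ and supported in $B(K,\delta/2)$, and extend the product by zero to $H^-$. For small $\varepsilon$ this gives $w$, by \eqref{eq:empty}.

(2) Take $w$ from (1) with $f=J_KTu$. Then $Tu-w$ extends $u$, and so $|Du|_E(K)\le|D(Tu-w)|(K)=0$.
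\end{proof}

The map $f\mapsto w$ is not linear. We will apply it only to countably many fixed functions, in terms of which we now expand the jump of $Tu$.

\subsection{Expansion of the jump}
Fix a patch $K$ and let $\Phi(y',t)=(y',\gamma(y')+t)$. This map is bi-Lipschitz with an absolute constant and preserves volume. Let $h>0$ be a small power of $2$. Let $\mathcal D_h$ be the family of half-open dyadic cubes $I\subset\R^{n-1}$ of side $\ell(I)\le h$ for which $K_I=K\cap(I\times\R)$ is nonempty. Denote by $\hat I$ the parent of $I$, and by $3I$ the open concentric cube of side $3\ell(I)$. For $I\in\mathcal D_h$ and $\ell=\ell(I)$ put
\[
W_I^+=\Phi(3I\times(\ell,4\ell)),\qquad W_I^-=\Phi(3I\times(-4\ell,-\theta\ell)),\qquad E_I=E\cap W_I^-.
\]
Here $\theta\in(0,1/2]$ is chosen as follows. For $x\in K_I$, by \eqref{eq:empty}, the set $E\cap B(x,\ell)$ lies in the union of $W_I^-$ and a strip of volume $3^{n-1}\theta\ell^n$. By Lemma \ref{lem:density} we can fix $\theta$, independently of $K$, so that $|E_I|\ge c\,\ell^n$.

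We have $W_I^\pm\subset B(x,C\ell(I))$ for $x\in K_I$. So for small $h$ the set
\[
G_{K,h}=K\cup\bigcup_{I\in\mathcal D_h}\overline{W_I^+}
\]
is compact, lies in $B(K,Ch)$, and meets $E$ only in $K$. Finally, define a seminorm on $BV(E)$ by
\[
p_{K,h}(u)=\sum_{I\in\mathcal D_h,\ \ell(I)<h}\ell(I)^{n-1}|u_{E_I}-u_{E_{\hat I}}|.
\]

\begin{lemma}\label{lem:expansion}
There is a constant $M_0$ such that the following holds for every patch $K$ and all small $h$.
\begin{enumerate}
\item $p_{K,h}(u)\le M_0\|u\|$ for all $u\in BV(E)$, and $p_{K,h}(u)\to0$ as $h\to0$.
\item There are linear functionals $b_I$ on $BV(E)$, $I\in\mathcal D_h$, such that $J_KTu=\sum_Ib_I(u)\chi_{K_I}$ in $L^1(K)$ and
\[
\sum_I|b_I(u)|\,\HH(K_I)\le C\big(p_{K,h}(u)+|D(Tu)|(G_{K,h})\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=Tu$. The sets $W_I^\pm$ are bi-Lipschitz images of boxes of bounded eccentricity. They have bounded overlap, and $|W_I^\pm\cap W_{\hat I}^\pm|\ge c\,\ell(I)^n$. The Poincar\'e inequality on these sets gives
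\begin{align*}
\ell(I)^{n-1}|u_{E_I}-u_{E_{\hat I}}|&\le C|Dv|(W_I^-\cup W_{\hat I}^-),\\
\ell(I)^{n-1}|v_{W_I^+}-v_{W_{\hat I}^+}|&\le C|Dv|(W_I^+\cup W_{\hat I}^+).
\end{align*}
Summing the first inequality gives the bound in (1). The limit in (1) holds because $p_{K,h}(u)$ is a tail of a convergent series.

Let $a_I=v_{W_I^+}-u_{E_I}$. Put $b_I=a_I$ if $\ell(I)=h$, and $b_I=a_I-a_{\hat I}$ if $\ell(I)<h$. These are linear in $u$. Since $\HH(K_I)\le C\ell(I)^{n-1}$, the two inequalities give
\[
\sum_{\ell(I)<h}|b_I|\,\HH(K_I)\le C\big(p_{K,h}(u)+|Dv|(G_{K,h})\big).
\]
So $\sum_Ib_I\chi_{K_I}$ converges absolutely in $L^1(K)$. Its partial sums by generations are $\sum_{\ell(I)=2^{-m}}a_I\chi_{K_I}$, and these converge to $J_Kv$ almost everywhere by \eqref{eq:traces}. The terms of the top generation have disjoint supports, so
\[
\sum_{\ell(I)=h}|b_I|\,\HH(K_I)\le\|J_Kv\|_{L^1(K)}+\sum_{\ell(I)<h}|b_I|\,\HH(K_I).
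\]
As $\|J_Kv\|_{L^1(K)}=|Dv|(K)\le|Dv|(G_{K,h})$, this proves (2).
\end{proof}

We have to sum these estimates over infinitely many patches. The sets $G_{K,h}$ can be made disjoint. The sets $W_I^-$ of different patches, however, may be nested to any depth. The next lemma shows that the seminorms can be summed nevertheless.

\begin{lemma}\label{lem:summing}
Let $K_1,\dots,K_k,K$ be disjoint patches, with $k\ge0$. Suppose that $p=\sum_{j\le k}p_{K_j,h_j}$ satisfies $p\le M\|\cdot\|$ for some $M\ge M_0$. Then for every $\varepsilon>0$ we have $p+p_{K,h}\le(M+\varepsilon)\|\cdot\|$ for all sufficiently small $h$.
\end{lemma}

\begin{proof}
Otherwise there are powers of two $t_i\to0$ and functions $u_i$ with $\|u_i\|=1$ and
\[
p(u_i)+p_{K,t_i}(u_i)>M+\varepsilon.
\]
The functions $Tu_i$ are bounded in $BV(\R^n)$. Passing to a subsequence, we may assume that $u_i\to u$ in $L^1_\loc(E)$ for some $u\in BV(E)$.

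Let $\beta=\varepsilon/(4M)$. By Lemma \ref{lem:lifting}(2) there is a Lipschitz function $0\le\eta\le1$, equal to $1$ near $K$, with compact support disjoint from $K_1,\dots,K_k$, and with $\int\eta\,\d|Du|_E<\beta$. Put
\[
w_i=\eta(u_i-u),\qquad\alpha_i=\int\eta\,\d|Du_i|_E .
\]
Then $w_i\to0$ in $L^1(E)$, and \eqref{eq:Leibniz} gives
\[
\|w_i\|\le\alpha_i+\beta+o(1),\qquad\|u_i-w_i\|\le1-\alpha_i+\beta+o(1).
\]
Only finitely many of the sets $E_I$ that occur in $p$ meet $\spt\eta$. Hence $p(w_i)\to0$, and
\[
p(u_i)\le p(u_i-w_i)+o(1)\le M(1-\alpha_i+\beta)+o(1).
\]
For large $i$ we have $u_i=u+w_i$ on all the sets $E_I$ that occur in $p_{K,t_i}$. So Lemma \ref{lem:expansion}(1) gives
\[
p_{K,t_i}(u_i)\le p_{K,t_i}(u)+M_0\|w_i\|\le M(\alpha_i+\beta)+o(1).
\]
The two bounds add up to $M+\varepsilon/2+o(1)$, a contradiction.
\end{proof}

\subsection{Removing the jumps}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
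{\sc Step 1: choice of patches and scales.} The set $\Sigma$ is a countable union of patches. By inner regularity there is an at most countable family of disjoint patches $K_j$ with $\HH(\Sigma\setminus\bigcup_jK_j)=0$. We choose $h_1,h_2,\dots$ successively, so that the sets $G_j=G_{K_j,h_j}$ are disjoint and
\[
\sum_{j\le k}p_{K_j,h_j}\le(M_0+1-2^{-k})\|\cdot\|\qquad\text{for every }k.
\]
The inequality can be achieved by Lemma \ref{lem:summing}. Disjointness can be achieved because $G_1,\dots,G_{k-1}$ are compact and do not meet $K_k$, while $G_k\subset B(K_k,Ch_k)$.

\smallskip
{\sc Step 2: the operator.} Let $b_{j,I}$ be the functionals of Lemma \ref{lem:expansion} for $K_j$ and $h_j$. Let $w_{j,I}$ be the function given by Lemma \ref{lem:lifting}(1) for the patch $K_j$ and the characteristic function of $(K_j)_I$. Define
\[
T_1u=Tu-\sum_j\sum_Ib_{j,I}(u)\,w_{j,I}.
\]
The series converges absolutely in $BV(\R^n)$, since
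\[
\sum_{j,I}|b_{j,I}(u)|\,\|w_{j,I}\|_{BV(\R^n)}\le C\sum_j\big(p_{K_j,h_j}(u)+|D(Tu)|(G_j)\big)\le C\|u\|.
\]
Thus $T_1$ is a bounded linear extension operator. For $i\ne j$ we have $|Dw_{i,I}|(K_j)=0$. Hence $J_{K_j}T_1u=0$ for every $j$, by Lemma \ref{lem:expansion}(2), and so $|D(T_1u)|(\Sigma)=0$.

Set $T_2=\mathcal ST_1$, where $\mathcal S$ is given by Lemma \ref{lem:smoothing} for $F=E$. This is again a bounded linear extension operator $BV(E)\to BV(\R^n)$. Moreover, $|D(T_2u)|(\Sigma)=0$ and $T_2u$ is locally Lipschitz outside $E$.

\smallskip
{\sc Step 3: Sobolev functions.} Let $u\in W^{1,1}(E)$. By Theorem \ref{thm:PI} it has some extension $U\in W^{1,1}(\R^n)$. The function $w=T_2u-U$ vanishes on $E$, and $|Dw|(\Sigma)=0$ because $|\Sigma|=0$. Lemma \ref{lem:onesided} gives $|Dw|(E)=0$. Therefore $D(T_2u)$ is absolutely continuous on $E$ as well as outside $E$. We conclude that $T_2u\in W^{1,1}(\R^n)$ and
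\[
\|T_2u\|_{W^{1,1}(\R^n)}=\|T_2u\|_{BV(\R^n)}\le C\|u\|_{BV(E)}\le C\|u\|_{W^{1,1}(E)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:domains}]
Clearly (3) implies (1).

Assume (1). By the open mapping theorem, every $u\in W^{1,1}(\Omega)$ has an extension with comparable norm. The density in (2) follows from the density of $C_c^\infty(\R^n)$ in $W^{1,1}(\R^n)$. Given $u\in BV(\Omega)$, take smooth functions $u_k\to u$ in $L^1(\Omega)$ with $\|u_k\|_{W^{1,1}(\Omega)}\to\|u\|_{BV(\Omega)}$, and extend them. A subsequence of the extensions converges in $L^1_\loc(\R^n)$ to a $BV$ extension of $u$ with controlled norm; compare \cite[Lemma 2.4]{KMS}. This gives (2).

Assume (2), and let $E=\overline\Omega$. Lemma \ref{lem:density}, applied to $\Omega$, and the Lebesgue density theorem give $|\partial\Omega|=0$. Since $\|u\|_{BV(\Omega)}\le\|u\|_{BV(E)}$, the set $E$ is a closed $BV$-extension set. The operator $T_2$ constructed above for $E$ satisfies
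\[
\|T_2(f|_E)\|_{W^{1,1}(\R^n)}\le C\|f\|_{BV(E)}\le C\|f\|_{W^{1,1}(\Omega)}\qquad\text{for }f\in C_c^\infty(\R^n).
\]
By density it extends to a bounded linear extension operator on $W^{1,1}(\Omega)$.
\end{proof}

Lemma \ref{lem:summing} depends on the fact that functions in $BV(E)$ do not jump at points where $E$ can be approached from its complement through a cone. The analogous statement fails in PI spaces, already when $E$ consists of two legs of a tripod \cite[Example 3.9]{CKLR}. So our proof does not settle the following.

\begin{question}\label{q:open}
Does every closed $BV$-extension set in a PI space admit a bounded linear extension operator for $W^{1,1}$?
\end{question}

\end{document}
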